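\documentclass[leqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{\mathcal F}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\G{\mathcal G}
\def\T{\mathcal T}
\def\bS{\mathbf S}
\def\d{\partial}
\def\eps{\varepsilon}
\def\loc{{\rm loc}}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}
\title[Long range scattering in the energy space]{Long range scattering in the energy space for one-dimensional Schr\"odinger equations}
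\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger equations on the line whose nonlinearity is the defocusing cubic one plus a gauge invariant term of order $p>9/2$, such as the cubic--quintic equation. When the nonlinearity is repulsive, we prove that every finite energy solution is asymptotic in $H^1$ to a free solution with a logarithmic phase correction. The data need not be localized, and neither the data nor the non-integrable term need be small. The proof rests on a family of interaction Morawetz identities indexed by the spectral parameter of the Lax operator. They yield space-time bounds which fail for the linear equation, and which force the scattering matrix of the Lax operator to converge.
\end{abstract}
\maketitle

\section{Introduction}
We study the large time behavior of finite energy solutions to
\begin{equation}\label{eq:NLS}
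 i\d_tu+\frac12\d_x^2u=|u|^2u+g(|u|^2)u,\quad x\in\R,\qquad u_{\mid t=0}=u_0\in H^1(\R).
\end{equation}
Here $g\in C^1([0,\infty);\R)$, the map $u\mapsto g(|u|^2)u$ is $C^2$ on $\C\simeq\R^2$, and
\begin{equation}\label{eq:g}
 g(0)=0,\qquad |g'(\rho)|\le C\rho^{(p-3)/2}\ \text{ for }0\le\rho\le1,\qquad\text{with }p>\frac92 .
\end{equation}
The model case is $|u|^2u+\mu|u|^{p-1}u$. Up to normalization, \eqref{eq:g} also covers every smooth nonlinearity $f(|u|^2)u$ with $f(0)=0<f'(0)$. The cubic term is long range, and $g$ destroys complete integrability. Our aim is to prove asymptotic completeness for \eqref{eq:NLS} in $H^1(\R)$, the space controlled by the conservation laws.

\subsection{Short range scattering}
Let $U(t)=e^{i\frac t2\d_x^2}$ and $\Sigma=\{f\in H^1;\ xf\in L^2\}$. For the defocusing power $|u|^{p-1}u$ with $p>3$, every solution with data in $\Sigma$ is asymptotic in $L^2$ to a free solution $U(t)u_+$ \cite{TY}. When $p\ge5$ the weight can be dropped, and all $H^1$ solutions scatter in $H^1$, by the results of Nakanishi \cite{Nak} and Dodson \cite{Dod}. We look for the long range counterpart of this statement.

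\subsection{Long range case: modified scattering}
In the presence of the cubic term, solutions are not asymptotically free \cite{Barab}. For localized data, the correct asymptotics is
\begin{equation}\label{eq:Ozawa}
 u(t,x)\sim e^{-i|\widehat u_+(x/t)|^2\log t}\,U(t)u_+(x),\qquad t\to+\infty .
\end{equation}
Ozawa \cite{Ozawa} constructed such solutions for small final states, and Hayashi and Naumkin \cite{HN98} proved that small localized initial data lead to \eqref{eq:Ozawa}; see also \cite{LS,KP,IT15,JS}. The resulting modified scattering operator was constructed in \cite{Ca01,HN06}, and expanded near the origin by Carles \cite{Ca24}. The account given in \cite{Ca24}, which was our starting point, shows how much this theory depends on smallness and on a hierarchy of weighted spaces.

Smallness has been removed from the final state problem by Kawamoto and Mizutani \cite{KM} and by Shen and Wu \cite{SW}, still in weighted spaces. For the Cauchy problem with $g=0$, inverse scattering gives \eqref{eq:Ozawa} for all $u_0\in\Sigma$ \cite{ZM,DZ03}. The work closest to ours is that of Deift and Zhou \cite{DZ02}. They treat $|u|^2u+\mu|u|^{p-1}u$ in the same range $p>9/2$, for $u_0\in\Sigma$ and for $\mu>0$ small in terms of $u_0$. Large data results conditional on a bound for the sup norm are given in \cite{GO}.

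Much less is known without weights. Ifrim and Tataru \cite{IT23} proved global $L^6_{t,x}$ and bilinear bounds for a broad class of defocusing cubic equations with small, non-localized data. These bounds do not identify an asymptotic state. For the integrable equation, Chen \cite{Chen} has recently shown that asymptotics with a fixed profile, as in \eqref{eq:Ozawa}, can fail, and has studied a generalized form of modified scattering. Accordingly, we prescribe the phase only to leading order.

\begin{definition}\label{def}
A solution $u\in C([0,\infty);H^1)$ of \eqref{eq:NLS} has \emph{modified scattering} if there are $u_+\in H^1$ and a real measurable function $S(t,\xi)$, locally Lipschitz in $t$, such that, as $t\to+\infty$,
\begin{gather}
 \big\|u(t)-e^{iS(t,-i\d_x)}U(t)u_+\big\|_{H^1}+\big\|u(t)-e^{iS(t,x/t)}U(t)u_+\big\|_{L^2}\longrightarrow0,\label{eq:asym}\\
 t\,\d_tS(t,\cdot)\longrightarrow-|\widehat u_+|^2\quad\text{in }L^1_\loc(\R).\label{eq:phase}
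\end{gather}
\end{definition}

Thus $S=-(|\widehat u_+|^2+o(1))\log t$, and both $|\widehat u(t,\xi)|^2$ and $t|u(t,t\xi)|^2$ converge to $|\widehat u_+|^2$ in $L^1$. In particular $|\widehat u_+|$ is determined by $u$, whereas the argument of $\widehat u_+$ can be absorbed into $S$.

\subsection{Main result}
\begin{theorem}\label{theo:main}
Assume \eqref{eq:g}. The solution of \eqref{eq:NLS} has modified scattering in each of the following cases.
\begin{enumerate}
\item The function $\rho\mapsto\rho+g(\rho)$ is nondecreasing, and $u_0\in H^1$ is arbitrary.
\item The norm $\|u_0\|_{H^1}$ is sufficiently small.
\item The solution exists for all $t\ge0$, $\|u_0\|_{L^2}^2\le m$, and $\limsup_{t\to\infty}\|u(t)\|_{L^\infty}<\delta$, where $\delta>0$ depends only on $g$ and $m$.
\end{enumerate}
In all these cases, $u\in L^q([0,\infty)\times\R)$ for every $q>5$.
\end{theorem}

The first case includes $|u|^2u+\mu|u|^{p-1}u$ for all $\mu\ge0$ and $p>9/2$, in particular the defocusing cubic--quintic equation. For $g\ne0$ we know of no earlier description of the asymptotics of general $H^1$ solutions, even small ones. Modified scattering implies $\|u(t)\|_{L^\infty}\to0$. So the third case shows that, whatever the sign of $g$, a global solution has modified scattering if and only if its sup norm tends to zero.

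\begin{remark}
Free solutions with $H^1$ data need not belong to $L^q_{t,x}$ when $q<6$. The range $5<q<6$ is an effect of the cubic repulsion.
\end{remark}

\begin{remark}
The theorem gives no rate of convergence. It does not address perturbations of order $3<p\le9/2$, nor a focusing cubic term.
\end{remark}

\subsection{Outline}
As in \cite{DZ02}, we follow the scattering data of the Lax operator of the cubic equation along the non-integrable flow. The weighted Riemann--Hilbert estimates of \cite{DZ02} are not available here: the reflection coefficient has no regularity, and its modulus may approach one. We work instead with Weyl functions, whose properties are gathered in Section~\ref{sec:prelim}.

Section~\ref{sec:morawetz} contains the main new ingredient, an interaction Morawetz identity for each spectral parameter in the upper half-plane. It combines the bilinear virial method \cite{PV,CGT} with local conservation laws of the kind used in \cite{HKV}. It may be viewed as an exact, large data version of the frequency localized estimates of \cite{IT23}. The integration over the spectral parameter was suggested by the kinetic formulation of gas dynamics \cite{LPT}.

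In Section~\ref{sec:data} we show that the scattering matrix converges, with no loss of mass or energy. In Section~\ref{sec:modulus} we blow up the solution at scale $\sqrt t$ around almost every ray $x=vt$, and identify the limit by an isomonodromy argument going back to Its \cite{Its}. This gives the modulus of $u$. The phase is computed in Section~\ref{sec:phase}.

\subsection{Notations}
We use the unitary Fourier transform $\F f=\widehat f$, with kernel $(2\pi)^{-1/2}e^{-ix\xi}$, and the factorization
\[
 U(t)=M(t)D(t)\F M(t),\qquad M(t)=e^{i\frac{x^2}{2t}},\quad D(t)f(x)=(it)^{-1/2}f(x/t).
\]
We write $\rho=|u|^2$ and
\[
 a(x)=\sup_{I\ni x}\Big(\frac1{|I|}\int_I\rho\Big)^{1/2},
\]
where $I$ runs over compact intervals. Thus $\|a\|_{L^q}\lesssim\|u\|_{L^q}$ for $q>2$, and $a\le\|u\|_{L^\infty}$. The spectral parameter is $z=\xi+i\kappa\in\C_+$, and
\[
 \sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\Omega(u)=\begin{pmatrix}0&u\\\bar u&0\end{pmatrix}.
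\]
Hardy spaces are denoted by $\mathcal H^r$; for the classical facts about them we refer to \cite{Garnett}. Implicit constants may depend on $g$ and on a bound $m$ for the mass $\|u\|_{L^2}^2$.

\section{Technical preliminaries}\label{sec:prelim}
Most of this section is classical, see \cite{SyW,Den}. We include short proofs adapted to our normalization.

\subsection{Weyl functions}
For $u\in L^2_\loc(\R)$, consider the Zakharov--Shabat system \cite{ZS}
\begin{equation}\label{eq:ZS}
 \d_x\psi=\A\psi,\qquad\A=\tfrac{iz}2\sigma_3+\Omega(u).
\end{equation}
Its solutions satisfy
\begin{equation}\label{eq:flux}
 \d_x(|\psi_2|^2-|\psi_1|^2)=\kappa|\psi|^2 .
\end{equation}
The transfer matrix $\T(x,y)$ is entire in $z$, and belongs to $SU(1,1)$ for real $z$. The ratios $\Gamma_-=\psi_1/\psi_2$ and $\Gamma_+=\psi_2/\psi_1$ solve
\begin{equation}\label{eq:riccati}
 \d_x\Gamma_-=iz\Gamma_-+u-\bar u\Gamma_-^2,\qquad\d_x\Gamma_+=-iz\Gamma_++\bar u-u\Gamma_+^2 .
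\end{equation}
The substitution $u(x)\mapsto-\bar u(-x)$ exchanges these equations, so each statement about $\Gamma_-$ has a mirror image for $\Gamma_+$. We set
\[
 \Gamma=\Gamma_-,\qquad b=|\Gamma|^2,\qquad\bar u\Gamma=\alpha+i\beta,\qquad\alpha_0=\frac{\kappa b}{1-b},
\]
with $\alpha,\beta$ real. Then
\begin{equation}\label{eq:bx}
 \d_xb=2(1-b)\alpha-2\kappa b=2(1-b)(\alpha-\alpha_0).
\end{equation}

\begin{lemma}\label{lem:weyl}
For $z\in\C_+$, each equation in \eqref{eq:riccati} has a unique solution on $\R$ with $|\Gamma_\pm|\le1$. It is holomorphic in $z$, and converges locally uniformly in $(x,z)$ when $u$ converges weakly in $L^2_\loc$. Moreover,
\begin{gather}
 |\Gamma(x)|\le\int_0^\ell e^{-\kappa s}|u(x-s)|ds+e^{-\kappa\ell},\qquad0<\ell\le\infty,\label{eq:upper}\\
 1-b(x)\gtrsim\kappa\ell\qquad\text{if }\int_{x-\ell}^x|u|\le1\text{ and }\kappa\ell\le1 .\label{eq:lower}
\end{gather}
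In particular, $(1-b)^{-1}\lesssim1+a/\kappa$.
\end{lemma}
\begin{proof}
By \eqref{eq:bx}, the closed unit disc is invariant for increasing $x$, and there $\d_x|\Gamma|\le|u|-\kappa|\Gamma|$. This gives \eqref{eq:upper}. Existence follows by Ascoli's theorem from the solutions vanishing at $x=-n$.

If $|\Gamma|\le1$ on $\R$, then \eqref{eq:flux} shows that the corresponding $\psi$ satisfies
\[
 |\psi_2(x)|^2(1-b(x))\ge\kappa\int_{-\infty}^x|\psi|^2 .
\]
Two such solutions have a constant Wronskian which is integrable at $-\infty$, so they are proportional. Holomorphy and continuity follow from this uniqueness and from compactness. The last display and Gronwall's lemma give \eqref{eq:lower}. For the final claim, take $\ell=1/(\kappa+a(x))$.
\end{proof}

For $z=i\kappa$ we have $\Gamma=\int_0^\infty e^{-\kappa s}(u-\bar u\Gamma^2)(\cdot-s)ds$. Hence, as $\kappa\to\infty$, $\kappa\Gamma\to u$ in $L^2$ if $u\in L^2$. If $u\in H^1$, differentiating this formula gives
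\begin{equation}\label{eq:large}
 \kappa\Gamma\to u\text{ in }H^1,\qquad\kappa\|\Gamma\|_{H^1}\lesssim\|u\|_{H^1}\quad\text{for }\kappa\ge2\|u\|_{L^\infty}.
\end{equation}
We shall also use
\[
 \omega=\Gamma_-\Gamma_+,\qquad h=\RE\frac{1+\omega}{1-\omega},\qquad\Theta=|\Gamma_-|+|\Gamma_+|.
\]
The function $h$ is positive and harmonic in $z$, and
\begin{equation}\label{eq:omega}
 \d_x\omega=(\bar u\Gamma_-+u\Gamma_+)(1-\omega).
\end{equation}

\subsection{Scattering data of an $L^2$ potential}
Let $u\in L^2$, and put
\[
 \Lambda_-(x)=\int_{-\infty}^x\bar u\Gamma_-,\qquad\Lambda_+(x)=-\int_x^\infty u\Gamma_+,\qquad\Lambda=\int_\R\bar u\Gamma_-,\qquad T=e^{-\Lambda}.
\]
By \eqref{eq:bx} and \eqref{eq:omega},
\begin{equation}\label{eq:Lambda}
 \RE\Lambda_-=-\frac12\log(1-b)+\int_{-\infty}^x\alpha_0,\qquad\Lambda=\Lambda_-+\Lambda_++\log(1-\omega).
\end{equation}
The Jost solutions of \eqref{eq:ZS} are
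\[
 \psi_+=e^{izx/2+\Lambda_+}\binom1{\Gamma_+},\qquad\psi_-=e^{-izx/2+\Lambda_-}\binom{\Gamma_-}1 .
\]

\begin{lemma}\label{lem:plancherel}
Let $u\in L^2$. There are nonnegative $\nu_-(x;\cdot),\nu\in L^1(\R)$, with integrals $\int_{-\infty}^x\rho$ and $\int_\R\rho$ respectively, such that
\[
 \Lambda_-(x;z)=i\int\frac{\nu_-(x;\eta)}{z-\eta}d\eta,\qquad\Lambda(z)=i\int\frac{\nu(\eta)}{z-\eta}d\eta .
\]
On the real line, $2\pi\nu_-=-\log(1-b)$ and $\pi\nu=-\log|T|$ almost everywhere. If $u_n\to u$ in $L^2$, the boundary values of $\Gamma_\pm(x;\cdot)$ and $\Lambda_\pm(x;\cdot)$ converge in measure. If $u\in H^1$, then
\begin{equation}\label{eq:trace}
 \int\eta^2\nu(\eta)d\eta=\|\d_xu\|_{L^2}^2+\|u\|_{L^4}^4 .
\end{equation}
\end{lemma}
\begin{proof}
We have $\RE\Lambda_-\ge0$ and $\kappa\Lambda_-(x;i\kappa)\to\int_{-\infty}^x\rho$. Herglotz's theorem gives the representation of $\Lambda_-$, with a positive measure of that mass. For $y<x$,
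\[
 e^{\Lambda_-(x)-\Lambda_-(y)}=e^{iz(x-y)/2}\big(\T_{22}(x,y)+\T_{21}(x,y)\Gamma(y)\big)
\]
is bounded, and bounded away from zero, near every real point. So the singular part of the measure does not depend on $x$. By \eqref{eq:flux} for $\psi_-$, the boundary value of $\RE\Lambda_-+\frac12\log(1-b)$ does not depend on $x$ either, and by \eqref{eq:Lambda} it lies between $0$ and $\RE\Lambda_-$. Letting $x\to-\infty$, we see that both vanish. The statement for $\Lambda$ follows from \eqref{eq:Lambda}: the function $\log(1-\omega)$ has bounded imaginary part, hence is the Poisson integral of its boundary values.

If $u_n\to u$ in $L^2$, then $\Gamma_n(x;\cdot)\to\Gamma(x;\cdot)$ weakly in $\mathcal H^2$. Each term of $2\pi\int\nu_-=\sum_{j\ge1}j^{-1}\int|\Gamma|^{2j}$ is weakly lower semicontinuous, and the sums converge. Hence each term converges, and $\Gamma_n\to\Gamma$ in $L^2$. By Scheff\'e's lemma, $\nu_-$ converges in $L^1$, so its Hilbert transform converges in measure.

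Finally, using \eqref{eq:riccati} twice at $z=i\kappa$, we obtain
\begin{equation}\label{eq:Kkappa}
\begin{aligned}
 \int\frac{\kappa^2\eta^2}{\kappa^2+\eta^2}\nu\,d\eta&=\kappa^2\big(\|u\|_{L^2}^2-\kappa\RE\Lambda(i\kappa)\big)\\
 &=\RE\int\big(\kappa\,\d_x\bar u\,\d_x\Gamma+\kappa\,\bar u\,\d_x\bar u\,\Gamma^2+\kappa^2\bar u^2\Gamma^2\big)dx,
\end{aligned}
\end{equation}
and \eqref{eq:trace} follows from \eqref{eq:large}.
\end{proof}

Consider the matrix solution $E=T(\psi_+,\psi_-)$, and let $Z=Ee^{-izx\sigma_3/2}$. By \eqref{eq:Lambda} we have $|e^{-\Lambda_\pm}|^2\le1-|\Gamma_\pm|^2$, and
\begin{equation}\label{eq:Z}
 Z=\frac1{1-\omega}\begin{pmatrix}1&\Gamma_-\\\Gamma_+&1\end{pmatrix}\begin{pmatrix}e^{-\Lambda_-}&0\\0&e^{-\Lambda_+}\end{pmatrix},\qquad\det Z=T,\qquad|Z|^2\le2h,
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm. For real $z$, the map $\psi\mapsto\psi^\sharp=\sigma_1\bar\psi$ preserves \eqref{eq:ZS}. Lemma~\ref{lem:plancherel} gives $\det(\psi_+,\psi_+^\sharp)=\det(\psi_-^\sharp,\psi_-)=1$. Therefore, for almost every $\xi\in\R$,
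\begin{equation}\label{eq:S}
 \sigma_1\bar E\sigma_1=E\,\bS,\qquad\bS=\bar T\begin{pmatrix}1&-\bar B\\B&1\end{pmatrix},\qquad B=\det(\psi_+,\psi_-^\sharp).
\end{equation}
Taking determinants, $\det\bS=\bar T/T=e^{2i\IM\Lambda}$, and $\bS=\bS[u]$ is unitary. It depends continuously on $u\in L^2$ for the topology of $L^1_\loc(d\xi)$.

For $y<x$, the propagator of the linearized equation $\d_x\gamma=(iz-2\bar u\Gamma)\gamma$ has modulus
\begin{equation}\label{eq:K}
 K(x,y)=\exp\Big(-\int_y^x(\kappa+2\alpha)\Big)\le e^{-\kappa(x-y)}\frac{1-b(x)}{1-b(y)}.
\end{equation}
The inequality comes from \eqref{eq:bx}, and holds for all $u\in L^2_\loc$.

\begin{lemma}\label{lem:int}
Let $\|u\|_{L^2}^2\le m$ and $|u|\le1$. For all $\kappa>0$ and $y<x$,
\begin{gather}
 \int\Theta(y)^2d\xi+\int\!\!\int_y^\infty e^{-\kappa(r-y)}\alpha_0(r)\,dr\,d\xi\lesssim\min\big(1,a(y)^2/\kappa\big),\label{eq:int1}\\
 \int\Theta(x)^2K(x,y)\,d\xi\lesssim1.\label{eq:int2}
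\end{gather}
\end{lemma}
\begin{proof}
Let $L(x)=-\frac12\int\log(1-b)d\xi$. Integrating \eqref{eq:Lambda} in $\xi$, we find
\[
 L'+\int\alpha_0\,d\xi=\pi\rho,\qquad\int\alpha_0\,d\xi\ge2\kappa L .
\]
Hence $\frac12\int b(y)d\xi\le L(y)\le\pi\int_0^\infty e^{-2\kappa s}\rho(y-s)ds$. The second term in \eqref{eq:int1} is at most $L(y)+\pi\int_0^\infty e^{-\kappa s}\rho(y+s)ds$. This proves \eqref{eq:int1}.

Denote by a tilde the quantities associated with $u\mathbf 1_{(-\infty,x)}$, evaluated at $y$. By \eqref{eq:Lambda},
\[
 K(x,y)\le\big|e^{\Lambda_-(y)-\Lambda_-(x)}\big|^2\le\frac{1-|\tilde\Gamma_+|^2}{|1-\tilde\omega|^2}\le\tilde h .
\]
By \eqref{eq:int1} and \eqref{eq:lower}, $\tilde\omega/(1-\tilde\omega)$ belongs to $\mathcal H^1(\{\IM z>\kappa\})$, so $\int(\tilde h-1)d\xi=0$. Since $\tilde h-1\ge-2|\tilde\omega|$, we get $\int|\tilde h-1|d\xi\le4\int|\tilde\omega|d\xi\lesssim1$. As $\Theta\le2$, \eqref{eq:int2} follows.
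\end{proof}

\subsection{Time evolution}
We call a solution of \eqref{eq:NLS} \emph{regular} if it belongs to $C(H^2\cap\Sigma)\cap C^1(L^2)$. On a compact time interval, every $H^1$ solution is the limit in $C(H^1)$ of regular solutions with the same mass \cite{Caz}. Set
\[
 \varphi=-ig(\rho)u,\qquad\B=\begin{pmatrix}-\frac i4z^2-\frac i2\rho&\frac i2\d_xu-\frac z2u\\[2pt]-\frac i2\d_x\bar u-\frac z2\bar u&\frac i4z^2+\frac i2\rho\end{pmatrix}.
\]
Equation \eqref{eq:NLS} is equivalent to
\begin{equation}\label{eq:curv}
 \d_t\A-\d_x\B+[\A,\B]=\Omega(\varphi).
\end{equation}
For a regular solution, $\Gamma$ is differentiable in $t$, and we define $\gamma$ by
\begin{equation}\label{eq:Gt}
 \d_t\Gamma=\B_{12}+2\B_{11}\Gamma-\B_{21}\Gamma^2+\gamma .
\end{equation}
Then $\gamma$ is bounded, and \eqref{eq:curv} gives
\begin{equation}\label{eq:gamma}
 \d_x\gamma=(iz-2\bar u\Gamma)\gamma+\varphi-\bar\varphi\Gamma^2,\qquad|\gamma(x)|\le2\int_{-\infty}^xK(x,y)|\varphi(y)|dy .
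\end{equation}
By approximation, \eqref{eq:Gt} and \eqref{eq:gamma} hold for $H^1$ solutions.

From now on we work on time intervals where $|u|\le1$. We may therefore assume $9/2<p\le5$, and we have $|\varphi|\lesssim|u|^p$.

\section{Morawetz estimates attached to the Lax operator}\label{sec:morawetz}

\subsection{The identity}
For $z\in\C_+$, define
\[
 Q_z=\iint\sgn(x-y)\,\alpha_0(x)\,\beta(y)\,dx\,dy .
\]
The contribution of $g$ will be expressed through
\[
 \G=\frac{\bar\varphi\Gamma_--\varphi\Gamma_+}{1-\omega},\qquad\G_1=\frac{\Gamma_+\gamma}{1-\omega}-\frac{\RE(\bar\Gamma\gamma)}{1-b}.
\]

\begin{proposition}\label{prop:identity}
For a regular solution, $\d_t\Lambda=\int\G\,dx$, and
\begin{equation}\label{eq:identity}
 \frac{dQ_z}{dt}=\kappa\int\frac{2(2-b)(\alpha-\alpha_0)^2+b^2\rho}{1-b}\,dx+\mathcal E_z,
\end{equation}
where
\begin{equation}\label{eq:error}
 |\mathcal E_z|\le2\int\big(|\Lambda|+|\Lambda_-|\big)|\G|\,dx+2\int\big(\alpha_0+|\beta|\big)|\G_1|\,dx .
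\end{equation}
\end{proposition}
\begin{proof}
By Galilean invariance we may assume $z=i\kappa$. From \eqref{eq:curv} and \eqref{eq:Gt},
\begin{align*}
 \d_t(\bar u\Gamma)&=\d_x\big(\B_{21}\Gamma+\tfrac i2\rho\big)+\bar\varphi\Gamma+\bar u\gamma,\\
 \d_tb&=2(1-b)\RE(\B_{21}\Gamma)-2\kappa\beta+2\RE(\bar\Gamma\gamma).
\end{align*}
By \eqref{eq:riccati}, \eqref{eq:omega} and \eqref{eq:gamma},
\[
 \bar\varphi\Gamma+\bar u\gamma=\G+\d_x\frac{\Gamma_+\gamma}{1-\omega},
\]
which proves the formula for $\d_t\Lambda$. Next, \eqref{eq:bx} and \eqref{eq:riccati} give
\begin{gather*}
 \alpha_0+i\beta=\bar u\Gamma+\tfrac12\d_x\log(1-b),\\
 \RE(\Gamma\d_x\bar u)=\d_x\alpha+\kappa\alpha-\rho+\alpha^2-\beta^2 .
\end{gather*}
We obtain the two balance laws
\begin{equation}\label{eq:balance}
\begin{gathered}
 \d_t(\alpha_0+i\beta)=\d_x\Big(\frac{\kappa\beta}{1-b}+i\Pi\Big)+\G+\d_x\G_1,\\
 \Pi=\rho-\kappa\alpha-\tfrac12\d_x\alpha-\tfrac12(\alpha^2-\beta^2).
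\end{gathered}
\end{equation}
We have $|\sgn*\,\alpha_0|\le\RE\Lambda$ and $\sgn*\,\beta=\IM(2\Lambda_--\Lambda)$. So the contribution $\mathcal E_z$ of $\G+\d_x\G_1$ to $dQ_z/dt$ satisfies \eqref{eq:error}. The remaining contribution is
\[
 2\int\Big(\alpha_0\Pi-\frac{\kappa\beta^2}{1-b}\Big)dx .
\]
Integrate the term in $\d_x\alpha$ by parts, and use
\[
 b\rho=\alpha^2+\beta^2,\qquad\d_x\alpha_0=\frac{2\kappa(\alpha-\alpha_0)}{1-b}.
\]
This contribution becomes
\[
 \kappa\int\frac{2(2-b)\,\alpha\,(\alpha-\alpha_0)+b^2\rho}{1-b}\,dx .
\]
Finally, by \eqref{eq:bx}, $\frac{2-b}{1-b}\alpha_0(\alpha-\alpha_0)$ is the $x$-derivative of a function of $b$. Its integral vanishes, and \eqref{eq:identity} follows.
\end{proof}

When $g=0$, multiplying \eqref{eq:identity} by $\kappa^3$ and letting $z=i\kappa\to i\infty$ gives back the usual interaction Morawetz identity. The new information lies at small $\kappa$.

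\subsection{The error term and the main term}
\begin{lemma}\label{lem:error}
Let $\|u\|_{L^2}^2\le m$, $|u|\le1$ and $0<\eps\le1/2$. For every $\kappa>0$,
\[
 \int|Q_z|d\xi\lesssim\frac1\kappa,\qquad\int|\mathcal E_z|d\xi\lesssim_\eps\frac{1+\kappa^{-\eps}}\kappa\int|u|^{p+\frac12}dx .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:plancherel}, $|Q_z|\le3m\kappa^{-1}\RE\Lambda$, which gives the first bound. The same lemma gives, for $2\le r<\infty$,
\[
 \big\||\Lambda|+|\Lambda_-(x)|\big\|_{L^{r'}_\xi}\lesssim_r\kappa^{-1/r}.
\]
Since $|1-\omega|\ge(1-b)/2$, we also have
\[
 |\G|\lesssim|\varphi|\Big(1+\frac a\kappa\Big)\Theta,\qquad|\G_1|\le\frac{2\Theta|\gamma|}{1-b}.
\]
In the first term of \eqref{eq:error}, apply H\"older's inequality in $\xi$ and \eqref{eq:int1}, with $r=2$ where $a(x)\le\kappa$, and with $r=1/\eps$ elsewhere. We get the bound $\kappa^{-1}(1+\kappa^{-\eps})\int a|\varphi|$.

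By \eqref{eq:gamma}, the second term contributes at most a constant times $\int|\varphi|(I_1+I_2)dy$, where
\[
 I_1(y)=\int\!\!\int_y^\infty\frac{\alpha_0K(x,y)}{1-b}dx\,d\xi,\qquad I_2(y)=\int\!\!\int_y^\infty\frac{|u|\sqrt b\,\Theta K(x,y)}{1-b}dx\,d\xi .
\]
From \eqref{eq:K}, Lemma~\ref{lem:weyl}, \eqref{eq:int1} and $a\le1$,
\[
 I_1\lesssim(1+a/\kappa)\min(1,a^2/\kappa)\lesssim a/\kappa .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:int2},
\[
 I_2(y)\le\Big(\frac{I_1(y)}\kappa\Big)^{1/2}\Big(\int_y^\infty\rho(x)\int\Theta(x)^2K(x,y)\,d\xi\,dx\Big)^{1/2}\lesssim\frac{a(y)^{1/2}}\kappa .
\]
We conclude with $\int a^{1/2}|u|^p\lesssim\int|u|^{p+1/2}$.
\end{proof}

For $u\in H^1$ and $u(x)\ne0$, define the local frequency scale
\[
 k(x)=\min\Big\{\kappa\ge|u(x)|;\ \kappa\sup_\xi|\Gamma(x;\xi+i\kappa)|\ge\tfrac14|u(x)|\Big\}.
\]
It is finite by \eqref{eq:large}. We set $k(x)=0$ if $u(x)=0$.

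\begin{lemma}\label{lem:coercive}
At every point $x$,
\[
 \int_{k/2}^{2k}\!\int\big((\alpha-\alpha_0)^2+b^2\rho\big)d\xi\,d\kappa\gtrsim\rho^2 .
\]
\end{lemma}
\begin{proof}
Suppose first that $0<k\le2|u|$. Then $|\Gamma|\ge1/10$ at some point of the line $\kappa=k$. Since $b^2$ is subharmonic, its integral over the disc of radius $k/2$ around this point is $\gtrsim k^2\ge\rho$.

Suppose now that $k>2|u|$, and let $k/2\le\kappa\le3k/4$. Then $\kappa|\Gamma|\le|u|/4$ for all $\xi$, so $b\le1/16$ and $\alpha_0\le\frac4{15}|u||\Gamma|$. Since $\Gamma(x;\cdot)\in\mathcal H^2$, we have $\int\Gamma^2d\xi=0$, and hence $\|\alpha\|_{L^2_\xi}=2^{-1/2}|u|\,\|\Gamma\|_{L^2_\xi}$. Using Cauchy's formula for the second inequality, we get
\[
 \int(\alpha-\alpha_0)^2d\xi\gtrsim\rho\,\|\Gamma(x;\cdot+i\kappa)\|_{L^2}^2\gtrsim\rho\,k\sup_\xi|\Gamma(x;\xi+ik)|^2\gtrsim\frac{\rho^2}k .
\]
It remains to integrate in $\kappa$.
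\end{proof}

\subsection{Space-time bounds}
\begin{proposition}\label{prop:spacetime}
There is $\delta=\delta(g,m)\in(0,1]$ with the following property. If $u$ is a regular solution on a compact interval $I$, with mass at most $m$ and $|u|\le\delta$, then
\[
 \int_I\!\int|u|^pk^{1/2}\,dx\,dt\lesssim1,\qquad\int_I\!\int|u|^q\,dx\,dt\lesssim_q1\quad\text{for all }q>5,
\]
uniformly in $I$.
\end{proposition}
\begin{proof}
Let $0<\theta<p-9/2$, so that $\theta<1/2$, and set $\varpi(\kappa)=\min(\kappa^\theta,\kappa^{-\theta})$. Integrate \eqref{eq:identity} over $I$, and then against $\varpi(\kappa)d\xi\,d\kappa$. Lemma~\ref{lem:error} with $\eps=\theta/2$ and Lemma~\ref{lem:coercive} give
\[
 \mathcal X:=\int_I\!\int\rho^2k\,\varpi(k)\le C_\theta\Big(1+\int_I\!\int|u|^{p+\frac12}\Big).
\]
In particular $\mathcal X$ is finite. The function $\kappa\varpi(\kappa)$ is increasing and $k\ge|u|$, so $\mathcal X\ge\int_I\!\int|u|^{5+\theta}$.

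Fix one value of $\theta$. Then $\int_I\!\int|u|^{p+1/2}\le\delta^{p-9/2-\theta}\mathcal X$, and for small $\delta$ we obtain $\int_I\!\int|u|^{p+1/2}\lesssim1$. Consequently $\mathcal X\lesssim_\theta1$ for every admissible $\theta$, which gives the $L^q$ bounds. Finally, $|u|\le\min(1,k)$ implies $|u|^{p-4}k^{1/2}\le k\varpi(k)$, which gives the first bound.
\end{proof}

\section{Convergence of the scattering data}\label{sec:data}
We remove the oscillation due to the cubic flow by setting
\[
 \widetilde\bS(t,\xi)=e^{it\xi^2\sigma_3/4}\,\bS[u(t)](\xi)\,e^{-it\xi^2\sigma_3/4}=\begin{pmatrix}\bar T&-\bar R_1\\\bar R_2&\bar T\end{pmatrix},
\]
where $R_1=e^{-it\xi^2/2}TB$ and $R_2=e^{it\xi^2/2}T\bar B$.

\subsection{Variation of the scattering matrix}
\begin{lemma}\label{lem:variation}
For a regular solution with $|u|\le1$,
\[
 \int\big(|\d_t\widetilde\bS|+|\d_t\IM\Lambda|\big)\frac{d\xi}{\langle\xi\rangle}\lesssim\int|u|^pk^{1/2}dx .
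\]
\end{lemma}
\begin{proof}
\emph{Step 1: perturbation formulas.} These are classical \cite{Kaup}. Since $u(t)\in L^1$, the Jost solutions are continuous up to the real axis. Let $\chi$ be $e^{-it\xi^2/4}\psi_+$ or its image under $\sharp$, and let $\chi'$ be $e^{it\xi^2/4}\psi_-$ or its image under $\sharp$. By \eqref{eq:curv},
\[
 (\d_x-\A)(\d_t-\B)\chi=\Omega(\varphi)\chi,
\]
and $(\d_t-\B)\chi$ vanishes at $+\infty$. The same holds for $\chi'$ at $-\infty$. To justify this, normalize the solutions at $x=\pm R$ and let $R\to\infty$. It follows that
\[
 \d_t\det(\chi,\chi')=\int\det(\chi,\Omega(\varphi)\chi')dx .
\]
Put $N=\int E^{\top}\diag(\bar\varphi,-\varphi)E\,dx$. By \eqref{eq:S}, the columns of $E$ satisfy $\psi_-^\sharp=E_1+BE_2$ and $\psi_+^\sharp=E_2-\bar BE_1$. Therefore
\[
 \d_tT=-N_{12},\qquad\d_tR_1=e^{-it\xi^2/2}N_{11},\qquad\d_tR_2=-e^{it\xi^2/2}N_{22}.
\]
Since $e^{2i\IM\Lambda}=\det\widetilde\bS$, it is enough to estimate $\int|N|\langle\xi\rangle^{-1}d\xi$.

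\emph{Step 2: one interval.} Let $J=[y,y+\ell]$ with $\int_J|u|\le1$. Its contribution to $N$ is
\[
 N_J=E(y)^{\top}F\,E(y),\qquad F(\xi)=\int_J\T(x,y)^{\top}\diag(\bar\varphi,-\varphi)\T(x,y)\,dx .
\]
For $x\in J$, write $\T(x,y)=e^{i\xi(x-y)\sigma_3/2}(1+\mathcal R)$. The Volterra equation for $\mathcal R$, Plancherel's theorem and Gronwall's lemma give $|\mathcal R|\lesssim1$ and $\|\mathcal R\|_{L^2_\xi}\lesssim\|u\|_{L^2(J)}$. By Plancherel's theorem again,
\[
 \|F\|_{L^2}\lesssim\|\varphi\|_{L^2(J)}+\|\varphi\|_{L^1(J)}\|u\|_{L^2(J)}\lesssim\|u\|_{L^{2p}(J)}^p .
\]
In the last step we interpolated between $L^{2p}(J)$ and $L^1(J)$.

The Fourier transform of $F$ is supported in $[-\ell,\ell]$. Hence $|F|^2\lesssim P_{1/\ell}*|F|^2$, where $P_\kappa$ is the Poisson kernel. By the mirror image of \eqref{eq:lower}, $h(y;\xi+i/\ell)\lesssim1$ and $h(y;i)\lesssim1$. A positive harmonic function dominates the Poisson integral of its boundary values, so
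\[
 \int|F|^2h(y;\xi)d\xi\lesssim\|F\|_{L^2}^2,\qquad\int h(y;\xi)\frac{d\xi}{\langle\xi\rangle^2}\lesssim1 .
\]
As $|E(y)|^2\le2h(y)$, the Cauchy--Schwarz inequality yields
\[
 \int|N_J|\frac{d\xi}{\langle\xi\rangle}\lesssim\|u\|_{L^{2p}(J)}^p .
\]

\emph{Step 3: summation.} Split $[-R,R]$ into intervals $J_j=[x_j,x_{j+1}]$ with $\int_{J_j}|u|=1$, except that the last integral may be smaller. By Fatou's lemma, it remains to prove, uniformly in $R$, that
\begin{equation}\label{eq:sum}
 \sum_j\|u\|_{L^{2p}(J_j)}^p\lesssim\int|u|^pk^{1/2}dx .
\end{equation}
Let
\[
 \Phi(x)=\int_{-\infty}^x|u(y)|^{2p}e^{-\int_y^x|u|}dy,
\]
so that $\|u\|_{L^{2p}(J_j)}^{2p}\le e\,\Phi(x_{j+1})$.

Fix $x$ with $u(x)\ne0$, and let $\ell\le\infty$ be maximal with $\int_{x-\ell}^x|u|\le1$. For this $\ell$, the last term in \eqref{eq:upper} is at most the first. By the definition of $k=k(x)$ and H\"older's inequality,
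\[
 \frac{|u(x)|}{4k}\le2\int_0^\ell e^{-ks}|u(x-s)|ds\lesssim\Phi(x)^{\frac1{2p}}k^{\frac1{2p}-1}.
\]
Thus $\Phi\gtrsim|u|^{2p}/k$. Where $\Phi>0$, this gives
\[
 (\sqrt\Phi)'+\frac12|u|\sqrt\Phi=\frac{|u|^{2p}}{2\sqrt\Phi}\lesssim|u|^pk^{1/2}.
\]
Therefore
\[
 \sqrt{\Phi(x_j)}\lesssim\int_{-\infty}^{x_j}e^{-\frac12\int_y^{x_j}|u|}\,|u(y)|^pk(y)^{1/2}dy,
\]
and \eqref{eq:sum} follows by summing a geometric series.
\end{proof}

\subsection{The limit carries all the mass and energy}
Until the last subsection of the paper, $u$ is a solution as in the third case of Theorem~\ref{theo:main}, with $\delta$ given by Proposition~\ref{prop:spacetime}. We fix $t_0$ such that $\sup_{t\ge t_0}\|u(t)\|_{L^\infty}<\delta$. By conservation of energy, $u$ is bounded in $H^1$, and constants may now depend on this bound. By approximation, $u\in L^q([0,\infty)\times\R)$ for all $q>5$.

We shall also use the usual interaction Morawetz identity \cite{PV,CGT}:
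\begin{equation}\label{eq:usual}
 \frac d{dt}\iint\sgn(x-y)\IM(\bar u\d_xu)(x)\rho(y)\,dx\,dy=\int\big((\d_x\rho)^2+2\rho P(\rho)\big)dx,
\end{equation}
where $P(\rho)=\int_0^\rho r(1+g'(r))dr$. Decreasing $\delta$, we have $P(\rho)\ge\rho^2/4$ for $t\ge t_0$. Since $\|u\|_{L^\infty}^5\lesssim\int\rho^{3/2}|\d_x\rho|$, we infer
\begin{equation}\label{eq:L5}
 \int_{t_0}^\infty\big(\|\d_x\rho\|_{L^2}^2+\|u\|_{L^\infty}^5\big)dt<\infty .
\end{equation}

\begin{proposition}\label{prop:data}
As $t\to\infty$, $\widetilde\bS(t)$ converges in $L^1_\loc(\R)$ to a unitary matrix $\bS_+$, with diagonal entries $\bar T_+$. The function $\nu_+=-\frac1\pi\log|T_+|$ satisfies
\[
 \int\nu_+d\xi=\|u_0\|_{L^2}^2,\qquad\int\xi^2\nu_+d\xi=\lim_{t\to\infty}\big(\|\d_xu(t)\|_{L^2}^2+\|u(t)\|_{L^4}^4\big).
\]
\end{proposition}
\begin{proof}
For regular solutions, Lemma~\ref{lem:variation} and Proposition~\ref{prop:spacetime} bound the total variation in time of $\widetilde\bS$ and of $\IM\Lambda$, in the norm of $L^1(\langle\xi\rangle^{-1}d\xi)$. By continuity of $\bS[\cdot]$, the bound for $\widetilde\bS$ extends to $u$ on $[t_0,\infty)$. This proves the convergence.

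For a regular solution, $\Lambda(t)-\Lambda(t_0)$ is bounded on $\C_+$. The real and imaginary parts of its boundary values are uniformly bounded in $L^1(\langle\xi\rangle^{-2}d\xi)$. After transfer to the unit disc, it is therefore uniformly bounded in $\mathcal H^1$. Such a bound is stable under locally uniform convergence, so it holds for $u$.

By \eqref{eq:trace}, the measures $\nu(t)d\xi$ are tight. Let $\mu$ be a narrow limit along some sequence $t_n\to\infty$. It has mass $\|u_0\|_{L^2}^2$, and
\[
 \Lambda(t_n;z)\longrightarrow\Lambda_\mu(z)=i\int\frac{d\mu(\eta)}{z-\eta}.
\]
On the disc, $\Lambda_\mu-\Lambda(t_0)$ belongs to $\mathcal H^1$. By the theorem of F.~and M.~Riesz, it is the Poisson integral of its boundary values. Hence $\mu$ is absolutely continuous. Moreover, $|T(t_n)|\le1$ and $T(t_n)\to T_+$ in $L^1_\loc(\R)$, so $T_+$ is the boundary value of $e^{-\Lambda_\mu}$. Thus $\mu=\nu_+d\xi$, whatever the sequence $t_n$.

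We turn to the energy. Let $z=i\kappa$ with $\kappa\ge2$. By Proposition~\ref{prop:identity} and \eqref{eq:omega}, and by approximation,
\[
 \d_t\Lambda=i\int g(\rho)\,\d_x\frac\omega{1-\omega}\,dx,\qquad\d_t\RE\Lambda=\int\d_xg(\rho)\,\frac{\IM\omega}{|1-\omega|^2}\,dx .
\]
We have $|\Gamma_\pm|\le\|u\|_{L^\infty}/\kappa$ and $\IM\omega=\IM\big(\Gamma_-(\Gamma_++\bar\Gamma_-)\big)$. By \eqref{eq:riccati},
\[
 \kappa(\Gamma_++\bar\Gamma_-)=\d_x(\Gamma_+-\bar\Gamma_-)+u(\Gamma_+^2-\bar\Gamma_-^2).
\]
So \eqref{eq:large} gives $\kappa^3\|\IM\omega\|_{L^2}\lesssim\|u\|_{L^\infty}$, and by \eqref{eq:g},
\[
 \kappa^3|\d_t\RE\Lambda(i\kappa)|\lesssim\|\d_x\rho\|_{L^2}\|u\|_{L^\infty}^{p-2}\lesssim\|\d_x\rho\|_{L^2}^2+\|u\|_{L^\infty}^5 .
\]
In view of \eqref{eq:Kkappa} and \eqref{eq:L5},
\[
 \sup_{\kappa\ge2}\Big|\int\frac{\kappa^2\xi^2}{\kappa^2+\xi^2}\big(\nu(t)-\nu_+\big)d\xi\Big|\longrightarrow0\quad\text{as }t\to\infty .
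\]
We let $\kappa\to\infty$ and use \eqref{eq:trace}.
\end{proof}

\section{Asymptotic behavior of the modulus}\label{sec:modulus}

\subsection{A rigidity lemma}
\begin{lemma}\label{lem:rigid}
Let $V_n\in L^2(\R)$ converge weakly in $L^2_\loc$ to $V$. Suppose that $e^{i\xi^2\sigma_3/4}\bS[V_n]e^{-i\xi^2\sigma_3/4}$ converges in $L^1_\loc$ to a constant matrix $\bS_0$, with diagonal entries $\bar T_0\ne0$. Then
\[
 V(x)=c\,e^{ix^2/2},\qquad\text{with }|c|^2=-\frac1\pi\log|T_0| .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: passing to the limit.} We have $|T_n|\le1$, so $T_n\to T_0$ in $\C_+$. By Lemma~\ref{lem:weyl}, $h_n\to h$, where $h$ and $\Gamma_\pm$ refer to $V$. By \eqref{eq:Z} and Montel's theorem, a subsequence of $Z_n(0;\cdot)$ converges in $\C_+$. The transfer matrices converge, so $Z_n(x;\cdot)$ converges for all $x$. The columns of the limit $Z$ are multiples of $(1,\Gamma_+)^\top$ and $(\Gamma_-,1)^\top$, and
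\[
 \det Z=T_0,\qquad|Z|^2\le2h .
\]
The harmonic majorant in \eqref{eq:Z} also shows that $Z_n(x;z)/(z+i)$ is bounded in $\mathcal H^2$. So the boundary values converge weakly in $L^2_\loc$, and we may pass to the limit in \eqref{eq:S}. The matrix
\[
 Y=Z\,e^{i(zx/2-z^2/4)\sigma_3}
\]
then solves \eqref{eq:ZS} with potential $V$, and satisfies
\begin{equation}\label{eq:jump}
 \sigma_1\bar Y\sigma_1=Y\bS_0\quad\text{for almost every real }z .
\end{equation}
By Morera's theorem, the formula $Y(z)=\sigma_1\overline{Y(\bar z)}\sigma_1\bS_0^{-1}$ extends $Y$ to an entire function, with $\det Y=T_0$.

\emph{Step 2: the form of $V$.} The function $\mathcal C=(\d_zY)Y^{-1}$ is entire, and $\mathcal C(z)=\sigma_1\overline{\mathcal C(\bar z)}\sigma_1$. In $\C_+$,
\begin{equation}\label{eq:C}
 \mathcal C=(\d_zZ)Z^{-1}+\frac i2(x-z)Z\sigma_3Z^{-1},
\end{equation}
where
\[
 Z\sigma_3Z^{-1}=\frac1{1-\omega}\begin{pmatrix}1+\omega&-2\Gamma_-\\2\Gamma_+&-1-\omega\end{pmatrix}.
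\]
Fix $x$. By Harnack's inequality, $|Z|^2\lesssim\langle z\rangle^2/\kappa$, hence $|\mathcal C|\lesssim\langle z\rangle^4|\IM z|^{-2}$ off the real axis. The maximum principle, applied to $(z^2-R^2)^2\mathcal C$ on $|z|\le R$, shows that $\mathcal C$ has polynomial growth. So it is a polynomial in $z$.

By \eqref{eq:lower}, $Z$ is bounded for $\kappa\ge1$, so $\d_zZ\to0$ as $z\to i\infty$. By \eqref{eq:upper}, $\Gamma_\pm=o(\kappa^{-1/2})$. Then \eqref{eq:C} forces
\[
 \mathcal C=\tfrac i2(x-z)\sigma_3+\mathcal C_0(x),\qquad\mathcal C_0\text{ off-diagonal}.
\]
The compatibility condition $\d_x\mathcal C=\frac i2\sigma_3+[\A,\mathcal C]$ reads
\[
 \mathcal C_0'=\tfrac{iz}2[\sigma_3,\mathcal C_0+\Omega(V)]+\tfrac{ix}2[\Omega(V),\sigma_3]+[\Omega(V),\mathcal C_0].
\]
Hence $\mathcal C_0=-\Omega(V)$ and $V'=ixV$, that is, $V=ce^{ix^2/2}$.

\emph{Step 3: the amplitude.} Take $x=0$, and let $\tau=\Gamma_-(0;0)=Y_{12}/Y_{22}$ at $z=0$. For real $z$, \eqref{eq:jump} gives
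\[
 |Y_{22}|^2-|Y_{12}|^2=|Y_{11}|^2-|Y_{21}|^2=|T_0|^2 .
\]
Since $V$ is even, $\Gamma_+(0;i\kappa)=-\overline{\Gamma_-(0;i\kappa)}$, so $Y_{21}/Y_{11}=-\bar\tau$ at $z=0$. Combining these facts with $\det Y=T_0$, we find
\begin{equation}\label{eq:tau}
 |T_0|=\frac{1-|\tau|^2}{1+|\tau|^2}.
\end{equation}
If $c=0$, then $\tau=0$ and we are done. Otherwise let $\lambda=|c|^2$. The equation $\d_zY=\mathcal CY$ shows that the second column $(f_1,f_2)^\top$ of $Z$ solves
\[
 f_1'=-izf_1-cf_2,\quad f_2'=-\bar cf_1,\qquad\text{so}\quad f_1''+izf_1'+(i-\lambda)f_1=0 .
\]
This column is bounded on the ray $\arg z=\pi/4$. Wronskians of this system are multiples of $e^{-iz^2/2}$, which is unbounded on that ray. So the bounded solution is unique up to a factor, and an integration by parts identifies it:
\[
 f_1(z)=\text{const}\cdot\int_0^\infty r^{i\lambda}\exp\Big(-\frac{r^2}2+e^{3i\pi/4}zr\Big)dr .
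\]
Writing $\mathbf\Gamma$ for Euler's function, we get
\[
 |\tau|^2=\lambda\Big|\frac{f_1(0)}{f_1'(0)}\Big|^2=\frac\lambda2\,\frac{|\mathbf\Gamma(\frac12+\frac{i\lambda}2)|^2}{|\mathbf\Gamma(1+\frac{i\lambda}2)|^2}=\tanh\frac{\pi\lambda}2 .
\]
By \eqref{eq:tau}, $|T_0|=e^{-\pi\lambda}$.
\end{proof}

\subsection{Blow-up along rays}
Set $W=\sqrt{\nu_+}$ and $w(t)=\F M(t)U(-t)u(t)$, so that $u(t)=M(t)D(t)w(t)$. For $v\in\R$ and $s\in[1,2]$, define
\begin{equation}\label{eq:V}
\begin{aligned}
 V_{t,v}(s,x)&=\sqrt t\,e^{-iv\sqrt t\,x-istv^2/2}\,u(st,stv+\sqrt t\,x)\\
 &=\frac{e^{ix^2/2s}}{(is)^{1/2}}\,w\Big(st,v+\frac x{s\sqrt t}\Big).
\end{aligned}
\end{equation}
This is a Galilean transformation followed by the scaling of the cubic equation. The parameter $z$ for $V_{t,v}$ corresponds to $v+z/\sqrt t$ for $u$. Under this correspondence $\Lambda_\pm$ are unchanged, while $\Gamma_-$ and $\bar\Gamma_+$ are multiplied by the phase factor in the first line of \eqref{eq:V}. Since $B=e^{i\xi x+\Lambda_++\bar\Lambda_-}(\bar\Gamma_--\Gamma_+)$, we obtain
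\begin{equation}\label{eq:covariance}
 e^{i\xi^2\sigma_3/4}\,\bS[V_{t,v}(1)](\xi)\,e^{-i\xi^2\sigma_3/4}=\widetilde\bS\big(t,v+\xi/\sqrt t\big).
\end{equation}

\begin{proposition}\label{prop:modulus}
As $t\to\infty$, $|w(t)|\to W$ in $L^2$. Moreover, for every $\eps>0$,
\begin{equation}\label{eq:cold}
 \|U(-t)u(t)\|_{L^2(|x|>\eps\sqrt t)}\longrightarrow0 .
\end{equation}
\end{proposition}
\begin{proof}
Consider the local average
\[
 w^\flat(t,v)=\frac12\int_{-1}^1w\big(t,v+x/\sqrt t\big)dx .
\]
We claim that $|w^\flat(t)|\to W$ locally in measure. If not, there are $\eps>0$, $t_n\to\infty$, and subsets $A_n$ of a bounded interval, with $|A_n|\ge2\eps$, on which $\big||w^\flat(t_n)|-W\big|\ge\eps$.

Apply the weak type maximal inequality to $|w(t_n)|^2$. We may then shrink $A_n$, keeping $|A_n|\ge\eps$, so that
\[
 \int_{-R}^R|V_{t_n,v}(1,x)|^2dx\lesssim\frac R\eps\qquad\text{for all }R>0,\ v\in A_n .
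\]
By Proposition~\ref{prop:data} and continuity of translations, $\widetilde\bS(t_n,v+\xi/\sqrt{t_n})-\bS_+(v)$ tends to zero in $L^1_\loc(dv\,d\xi)$. Along a subsequence, it tends to zero in $L^1_\loc(d\xi)$ for almost every $v$. Also $T_+\ne0$ almost everywhere, since $\nu_+\in L^1$.

The set of points which belong to infinitely many $A_n$ has measure at least $\eps$. Choose in it a point $v$ with these two properties. Along a further subsequence, $v\in A_n$ and $V_{t_n,v}(1)$ converges weakly in $L^2_\loc$. By \eqref{eq:V}, \eqref{eq:covariance} and Lemma~\ref{lem:rigid}, $|w^\flat(t_n,v)|\to W(v)$. This contradiction proves the claim.

Now $\|w^\flat(t)\|_{L^2}\le\|w(t)\|_{L^2}=\|W\|_{L^2}$, by Proposition~\ref{prop:data}. Fatou's lemma gives $\|w^\flat(t)\|_{L^2}\to\|W\|_{L^2}$, and then $|w^\flat(t)|\to W$ in $L^2$. By Plancherel's theorem,
\[
 \int\Big(1-\frac{\sin^2(x/\sqrt t)}{x^2/t}\Big)|U(-t)u(t)|^2dx=\|w(t)\|_{L^2}^2-\|w^\flat(t)\|_{L^2}^2\longrightarrow0 .
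\]
This proves \eqref{eq:cold}, which in turn gives $w(t)-w^\flat(t)\to0$ in $L^2$.
\end{proof}

We record two consequences of \eqref{eq:cold}. For every $R>0$,
\begin{equation}\label{eq:slow}
 \sup_{|x|\le R}\big\|w(t,\cdot+x/\sqrt t)-w(t)\big\|_{L^2}\to0,\qquad\|\F U(-t)u(t)-w(t)\|_{L^2}\to0 .
\end{equation}

\section{Asymptotic completeness}\label{sec:phase}

\subsection{The phase correction}
Convergence in $L^2$ does not allow us to pass to the limit in the cubic term of \eqref{eq:NLS}. We use instead \eqref{eq:Gt}, which is only quadratic in the potential.

\begin{proposition}\label{prop:phase}
As $t\to\infty$,
\[
 \sup_{1\le s\le2}\big\|w(st)-e^{-iW^2\log s}w(t)\big\|_{L^2}\longrightarrow0 .
\]
\end{proposition}
\begin{proof}
Let $\Gamma[V]$ denote the function $\Gamma_-$ of a potential $V$ at $z=i$. In \eqref{eq:Gt}, write
\[
 \Gamma^2\d_x\bar V=\d_x(\bar V\Gamma^2)-2\bar V\Gamma\d_x\Gamma,
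\]
and use \eqref{eq:riccati}. For $V=V_{t,v}$ we obtain
\begin{equation}\label{eq:weak}
 \d_s\Gamma=\d_xP_1+P_2+\gamma_{t,v}.
\end{equation}
Here $P_1,P_2$ are universal polynomials in $(V,\bar V,\Gamma)$, of degree at most two in $(V,\bar V)$. Like $\Gamma[V]$, they are multiplied by $e^{i\theta}$ when $V$ is.

By \eqref{eq:gamma}, \eqref{eq:K} and Lemma~\ref{lem:weyl},
\[
 |\gamma_{t,v}(s,x)|\lesssim t\int_0^\infty e^{-r/\sqrt t}\big[(1+\sqrt t\,a)|u|^p\big](st,stv+\sqrt t\,x-r)\,dr .
\]
Hence
\begin{equation}\label{eq:small}
 \int_\R\int_1^2\!\int_{-1}^1|\gamma_{t,v}|\,dx\,ds\,dv\lesssim\int_t^{2t}\!\!\int\big(t^{-1/2}|u|^p+|u|^{p+1}\big)\longrightarrow0 .
\end{equation}
Indeed, $u\in L^{p+1}_{t,x}$, and $|u|^p\le t^{1/3}|u|^{p+1}+t^{-(p-2)/3}|u|^2$ with $(p-2)/3>1/2$.

Let $t_n\to\infty$, and let $s_n\in[1,2]$ be a convergent sequence. The moduli converge in $L^2$. So it suffices to show that, along a subsequence,
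\[
 w(s_nt_n,v)-e^{-iW(v)^2\log s_n}w(t_n,v)\to0
\]
for almost every $v$ with $W(v)>0$. Define $\theta_n(s)$ and $V^0$ by
\begin{gather*}
 w(st_n,v)=|w(st_n,v)|\,e^{i\theta_n(s)-iW(v)^2\log s},\\
 V^0(s,x)=\frac{W(v)}{(is)^{1/2}}\,e^{ix^2/2s-iW(v)^2\log s}.
\end{gather*}
By Proposition~\ref{prop:modulus}, \eqref{eq:V}, \eqref{eq:slow} and \eqref{eq:small}, we can extract a subsequence such that, for almost every $v$:
\begin{itemize}
\item $e^{-i\theta_n}V_{t_n,v}-V^0\to0$ in $L^2([1,2]\times[-R,R])$ for all $R$, and also in $L^2_\loc(\R)$ at the times $s=1$ and $s=s_n$;
\item $\gamma_{t_n,v}\to0$ in $L^1([1,2]\times[-1,1])$.
\end{itemize}
Fix such a $v$, with $W(v)>0$.

The function $V^0$ solves the cubic equation. By the symmetries of \eqref{eq:riccati}, $\Gamma^0=\Gamma[V^0]$ has the form
\[
 \Gamma^0(s,x)=e^{ix^2/2s-iW(v)^2\log s}f\big(i\sqrt s-x/\sqrt s\big),
\]
with $f$ bounded and holomorphic in $\C_+$. So $\Gamma^0$ is smooth, and the defect $\gamma$ defined for $V^0$ by \eqref{eq:Gt} grows at most polynomially in $x$. This defect solves the equation in \eqref{eq:gamma} with $\varphi=0$, so it vanishes by \eqref{eq:K}. Thus $\Gamma^0$ satisfies \eqref{eq:weak} without the last term.

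By \eqref{eq:riccati}, $\Gamma^0(s,\cdot)$ does not vanish identically on any interval. We can therefore choose a smooth $\chi(s,x)$, supported in $|x|<1$, with $\int\chi\Gamma^0dx=1$ for all $s\in[1,2]$. For $V\in L^2_\loc(\R)$, set
\[
 \mathcal N(s,V)=\int\big(\Gamma[V]\,\d_s\chi-P_1\d_x\chi+P_2\chi\big)dx .
\]
By Lemma~\ref{lem:weyl}, $\mathcal N(s,\cdot)$ is continuous on $L^2_\loc$. Moreover,
\begin{gather*}
 |\mathcal N(s,V)|\lesssim1+\|V\|_{L^2(-1,1)}^2,\\
 \mathcal N(s,e^{i\theta}V)=e^{i\theta}\mathcal N(s,V),\qquad\mathcal N(s,V^0(s))=0 .
\end{gather*}
Let $c_n(s)=\int\chi\,\Gamma[V_{t_n,v}(s)]dx$. By \eqref{eq:weak} and dominated convergence,
\[
 \int_1^2|c_n'|\,ds\le\int_1^2\big|\mathcal N\big(s,e^{-i\theta_n(s)}V_{t_n,v}(s)\big)\big|ds+\iint|\chi\gamma_{t_n,v}|\longrightarrow0 .
\]
On the other hand, $c_n(1)-e^{i\theta_n(1)}$ and $c_n(s_n)-e^{i\theta_n(s_n)}$ tend to zero. Hence $e^{i\theta_n(s_n)}-e^{i\theta_n(1)}\to0$, which is the desired conclusion.
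\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}
We begin with the third case, in which the $L^q$ bounds have already been proved. Let $\widehat u_+=W$. By Proposition~\ref{prop:data}, $u_+\in H^1$.

Put $S=0$ where $W=0$. Where $W>0$, choose recursively an argument $S(2^n,\xi)$ of $w(2^n,\xi)$ such that
\[
 \eps_n:=S(2^{n+1})-S(2^n)+W^2\log2\in(-\pi,\pi],
\]
and interpolate linearly in $\log t$. Propositions~\ref{prop:modulus} and~\ref{prop:phase} show that $W(e^{i\eps_n}-1)\to0$ in $L^2$. Hence $\eps_n$, extended by zero, tends to zero in $L^1_\loc$. Since
\[
 t\,\d_tS=-W^2+\frac{\eps_n}{\log2}\quad\text{on }(2^n,2^{n+1}),
\]
this proves \eqref{eq:phase}. The same propositions now give $w(t)-e^{iS(t)}W\to0$ in $L^2$.

We have $U(t)u_+-M(t)D(t)W\to0$ in $L^2$, so the second term in \eqref{eq:asym} tends to zero. By \eqref{eq:slow},
\begin{equation}\label{eq:last}
 \F U(-t)u(t)-e^{iS(t)}W\longrightarrow0\quad\text{in }L^2 .
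\end{equation}
In particular $|\widehat u(t)|\to W$ in $L^2$. By Proposition~\ref{prop:data},
\[
 \limsup_{t\to\infty}\|\xi\widehat u(t)\|_{L^2}\le\|\xi W\|_{L^2},
\]
so $|\xi\widehat u(t)|\to|\xi|W$ in $L^2$. Thus \eqref{eq:last} holds with the weight $\langle\xi\rangle$, which completes the proof of \eqref{eq:asym}.

In the second case, the conservation laws and a continuity argument give global existence, with $\|u(t)\|_{H^1}\lesssim\|u_0\|_{H^1}$. So the third case applies.

In the first case the potential energy is nonnegative, so $u$ is global and bounded in $H^1$. We also have $P\ge0$, and \eqref{eq:usual} gives $\d_x\rho\in L^2_{t,x}$. Since
\[
 \|u\|_{L^\infty}^6\lesssim\|\rho\|_{L^1}\|\d_x\rho\|_{L^2}^2,
\]
the function $t\mapsto\|u(t)\|_{L^\infty}$ belongs to $L^6$. It is uniformly continuous, because $u$ is bounded in $H^1$ and Lipschitz in $H^{-1}$. Hence it tends to zero, and the third case applies again. \qed

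\begin{thebibliography}{99}

\bibitem{Barab} J.~E. Barab. Nonexistence of asymptotically free solutions for a nonlinear Schr\"odinger equation. {\em J. Math. Phys.}, 25:3270--3273, 1984.

\bibitem{Ca01} R.~Carles. Geometric optics and long range scattering for one-dimensional nonlinear Schr\"odinger equations. {\em Comm. Math. Phys.}, 220:41--67, 2001.

\bibitem{Ca24} R.~Carles. Dynamics near the origin of the long range scattering for the one-dimensional Schr\"odinger equation. arXiv preprint, February 2024.

\bibitem{Caz} T.~Cazenave. {\em Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{Chen} X.~Chen. Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS. arXiv:2608.02534, 2026.

\bibitem{CGT} J.~Colliander, M.~Grillakis, and N.~Tzirakis. Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations. {\em Comm. Pure Appl. Math.}, 62:920--968, 2009.

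\bibitem{DZ02} P.~Deift and X.~Zhou. Perturbation theory for infinite-dimensional integrable systems on the line. A case study. {\em Acta Math.}, 188:163--262, 2002.

\bibitem{DZ03} P.~Deift and X.~Zhou. Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space. {\em Comm. Pure Appl. Math.}, 56:1029--1077, 2003.

\bibitem{Den} S.~A. Denisov. Continuous analogs of polynomials orthogonal on the unit circle and Krein systems. {\em Int. Math. Res. Surv.}, Art. ID 54517, 2006.

\bibitem{Dod} B.~Dodson. Global well-posedness and scattering for the defocusing, $L^2$ critical, nonlinear Schr\"odinger equation when $d=1$. {\em Amer. J. Math.}, 138:531--569, 2016.

\bibitem{Garnett} J.~B. Garnett. {\em Bounded analytic functions}. Graduate Texts in Mathematics 236, Springer, 2007.

\bibitem{GO} V.~Georgiev and T.~Ozawa. On completeness of modified wave operators for defocusing NLS. arXiv:2509.15921, 2025.

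\bibitem{HKV} B.~Harrop-Griffiths, R.~Killip, and M.~Visan. Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$. {\em Forum Math. Pi}, 12, 2024.

\bibitem{HN98} N.~Hayashi and P.~Naumkin. Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations. {\em Amer. J. Math.}, 120:369--389, 1998.

\bibitem{HN06} N.~Hayashi and P.~Naumkin. Domain and range of the modified wave operator for Schr\"odinger equations with a critical nonlinearity. {\em Comm. Math. Phys.}, 267:477--492, 2006.

\bibitem{IT15} M.~Ifrim and D.~Tataru. Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension. {\em Nonlinearity}, 28:2661--2675, 2015.

\bibitem{IT23} M.~Ifrim and D.~Tataru. Global solutions for 1D cubic defocusing dispersive equations: Part~I. {\em Forum Math. Pi}, 11, 2023.

\bibitem{Its} A.~R. Its. Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations. {\em Soviet Math. Dokl.}, 24:452--456, 1981.

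\bibitem{JS} J.~Jendrej and T.~Salvi. High-order long-time asymptotics for small solutions to the one-dimensional nonlinear Schr\"odinger equation. arXiv:2602.19374, 2026.

\bibitem{KP} J.~Kato and F.~Pusateri. A new proof of long-range scattering for critical nonlinear Schr\"odinger equations. {\em Differ. Integral Equ.}, 24:923--940, 2011.

\bibitem{Kaup} D.~J. Kaup. A perturbation expansion for the Zakharov--Shabat inverse scattering transform. {\em SIAM J. Appl. Math.}, 31:121--133, 1976.

\bibitem{KM} M.~Kawamoto and H.~Mizutani. Modified wave operators for the defocusing cubic nonlinear Schr\"odinger equation in one space dimension with large scattering data. arXiv:2506.01871, 2025.

\bibitem{LS} H.~Lindblad and A.~Soffer. Scattering and small data completeness for the critical nonlinear Schr\"odinger equation. {\em Nonlinearity}, 19:345--353, 2006.

\bibitem{LPT} P.-L. Lions, B.~Perthame, and E.~Tadmor. Kinetic formulation of the isentropic gas dynamics and $p$-systems. {\em Comm. Math. Phys.}, 163:415--431, 1994.

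\bibitem{Nak} K.~Nakanishi. Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2. {\em J. Funct. Anal.}, 169:201--225, 1999.

\bibitem{Ozawa} T.~Ozawa. Long range scattering for nonlinear Schr\"odinger equations in one space dimension. {\em Comm. Math. Phys.}, 139:479--493, 1991.

\bibitem{PV} F.~Planchon and L.~Vega. Bilinear virial identities and applications. {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 42:261--290, 2009.

\bibitem{SW} J.~Shen and Y.~Wu. Modified wave operators for the critical long-range nonlinear Schr\"odinger equation. arXiv:2611.31754, 2026.

\bibitem{SyW} J.~Sylvester and D.~P. Winebrenner. Linear and nonlinear inverse scattering. {\em SIAM J. Appl. Math.}, 59:669--699, 1998.

\bibitem{TY} Y.~Tsutsumi and K.~Yajima. The asymptotic behavior of nonlinear Schr\"odinger equations. {\em Bull. Amer. Math. Soc.}, 11:186--188, 1984.

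\bibitem{ZM} V.~E. Zakharov and S.~V. Manakov. Asymptotic behavior of non-linear wave systems integrated by the inverse scattering method. {\em Soviet Phys. JETP}, 44:106--112, 1976.

\bibitem{ZS} V.~E. Zakharov and A.~B. Shabat. Interaction between solitons in a stable medium. {\em Soviet Phys. JETP}, 37:823--828, 1973.

\end{thebibliography}
\end{document}
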